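# Towards a Mori theory on compact complex manifolds

Claude

*Autonomous unpublished manuscript*

## Introduction

A projective manifold whose canonical bundle is not nef contains a rational curve of negative canonical degree [Mo82]. Peternell [Pe98] proved this for large classes of Kähler threefolds, and it is now known for all compact Kähler manifolds. We prove a version that holds without any Kähler hypothesis.

Let $X$ be a connected compact complex manifold. Let $V\subset X$ be an irreducible analytic subset of positive dimension, with desingularisation $\tilde V$. We call $V$ a *Mori subvariety* if neither $K_{\tilde V}$ nor the pull-back of $K_X$ to $\tilde V$ is pseudo-effective. The case $V=X$ is allowed. The Mori subvarieties of dimension one are exactly the rational curves $C$ with $K_X\cdot C<0$.

**Main Theorem.** *Let $X$ be any connected compact complex manifold.*

1. *$K_X$ is nef if and only if $X$ has no Mori subvariety.*
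2. *Every irreducible curve $C$ with $K_X\cdot C<0$ is contained in a Mori subvariety.*
3. *The cone of positive $dd^c$-closed currents of bidimension $(1,1)$ on $X$ is generated, as a closed convex cone, by those on which $K_X$ is non-negative and those supported on a finite union of Mori subvarieties.*
4. *Suppose $\dim X=3$ and $K_X$ is pseudo-effective.*
   - *(a) If $K_X$ is negative on some curve, then there is a rational curve $C$ with $-2\le K_X\cdot C\le -1$.*
   - *(b) $K_X$ is nef unless $X$ contains such a rational curve, or a surface bimeromorphic to a surface of class VII on which $K_X$ is not pseudo-effective.*

The examples following this introduction show that one cannot ask for rational curves in (1) or (2). They also show that (4a) needs both hypotheses, and that the surfaces in (4b) occur.

For Kähler threefolds the minimal model program is due to Höring and Peternell [HP16]. In higher dimension, Cao and Höring [CH20] reduced Mori's theorem to the uniruledness of Kähler manifolds with non-pseudo-effective canonical bundle, which Ou [Ou25] then proved. The Kähler cone and contraction theorems are in [HaP24] and [HX26]. A Kähler version of the Miyaoka–Mori theorem [MM86] is in [LSWZ26], and nef and big adjoint classes in Fujiki's class $\mathcal C$ are treated in [HLX26].

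By Ou's theorem, a Mori subvariety in class $\mathcal C$ is uniruled. So (1), (2) and (3) are non-Kähler counterparts of Mori's theorem, of the Miyaoka–Mori theorem and of the cone theorem. I know of no earlier general statement of this kind outside class $\mathcal C$.

The plan of the proof is that of [CH20]. One passes to the nef threshold of $K_X+t\omega$ and applies subadjunction to a component of the locus where positivity fails. Here $\omega$ is only a Hermitian form, so intersection numbers and the global positivity theorems for direct images are not available. Both steps have to be made local.

In Section 1 we study the degeneracy locus by a gluing argument modelled on Collins and Tosatti [CT15]. In Section 2 we prove a form of Kawamata's subadjunction [Ka98] for non-closed forms. It uses Berndtsson's theorem [Be09] in coordinate charts and, as in [BL16], norms of functionals on Bergman spaces. The singularities of the centre are controlled by a trace functional. Parts (1)–(3) follow in Section 3.

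For (4a), the usual argument breaks a curve repeatedly and stops because its Kähler degree drops. In Section 4 we minimise a singularity exponent instead.

I do not prove a contraction theorem. By Example A, minimal models need not exist in this generality.

## A Motivation

The following constructions are classical; compare [Bl56] and [Wi81]. They explain the shape of the Main Theorem.

**Example A.** *There is a threefold of Kodaira dimension two, without rational curves, whose canonical bundle has degree zero on all curves and is not nef. It has no terminal bimeromorphic model with nef canonical class.*

Let $B$ be the blow-up of a surface of general type at a point, with exceptional curve $e$. Let $L$ be ample on $B$. Remove the zero section from $L$ and divide by multiplication by $2$. This gives an elliptic bundle $f:X\to B$ with $K_X=f^*K_B$.

Every curve in $X$ is a fibre, because $f^*L$ is flat. On the Hopf surface $H=f^{-1}(e)$ the bundle $-K_X$ has a non-zero section with zeroes. So $K_X|_H$ is not pseudo-effective.

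Suppose $X'$ is a terminal model with $K_{X'}$ nef. A divisor over a point of $X'$ is Moishezon, and an exceptional divisor over a curve of $X'$ is uniruled. Hence $H$ is not contracted in $X'$. Passing through a common resolution, we get for every $\varepsilon>0$ a metric on $K_X$ with curvature $\geq-\varepsilon\omega$ which is smooth at the general point of $H$. Then $K_X|_H$ is pseudo-effective, a contradiction.

**Example B.** *There are a threefold, and a fourfold with effective canonical bundle, which contain a $K$-negative curve but no rational curve.*

The twistor space of a complex $2$-torus is a quotient $Z=(\mathcal O(1)\oplus\mathcal O(1))/\mathbf Z^4\to\mathbf P_1$. Given a manifold $B$ and a map $g:B\to \mathbf P_1$, put $X=B\times_{\mathbf P_1}Z$. Then $f:X\to B$ is a smooth family of tori with a section, and $K_X=f^*(K_B-2g^*\mathcal O(1))$. If $B$ has no rational curves, neither has $X$.

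For the threefold, take for $B$ a curve $\Gamma$ of genus two and for $g$ any non-constant map.

For the fourfold, let $A$ be a line bundle of large degree on $\Gamma$, generated by two sections. On $\Gamma\times\Gamma$, with diagonal $\Delta$, put $M=2\Delta+p_1^*(2A-K_\Gamma)$. Then $2M$ is globally generated. Let $B$ be the double cover branched along a smooth member of $|2M|$, and define $g$ by the two sections of $p_1^*A$. Now $K_X$ is the pull-back of the effective divisor $2\Delta+p_2^*K_\Gamma$, whose degree on $\Delta$ is $-2$.

## Preliminaries

**(0.1)** We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *form* is a smooth real $(1,1)$-form, not necessarily closed. We fix a Hermitian form $\omega$ on $X$. By $\kappa$ we denote the curvature form of a smooth metric on $K_X$.

A form $\gamma$ is called

- *pseudo-effective* if $\gamma+dd^cu\ge0$ for some quasi-psh function $u$;
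- *big* if $\gamma-\delta\omega$ is pseudo-effective for some $\delta>0$;
- *nef* if for every $\varepsilon>0$ there is a smooth $u$ with $\gamma+dd^cu\ge-\varepsilon\omega$.

We apply the same words to line bundles. By compactness of normalised quasi-psh functions, pseudo-effectivity is a closed condition. In particular, nef forms are pseudo-effective.

**(0.2)** Let $\pi:Y\to X$ be a composition of blow-ups with smooth centres. There is an effective exceptional $\mathbf Q$-divisor $E$, with a curvature form $\Theta(E)$, such that $\pi^*\omega-\Theta(E)>0$.

It follows that pseudo-effectivity and bigness are invariant under modifications. On a subvariety $V$ we define them by pull-back to $\tilde V$. A Hermitian form on $X$ is big on every $V$. Pseudo-effectivity of $K_{\tilde V}+\gamma$ does not depend on the choice of $\tilde V$ either.

**(0.3)** For a quasi-psh function $u$, let $\nu_x(u)$ be the Lelong number, normalised by $\nu_x(\log|f|^2)=\operatorname{ord}_xf$. Let $c_x(u)$ be the supremum of the $s$ for which $e^{-su}$ is integrable near $x$. The sets $\{\nu_x(u)\ge a\}$, $a>0$, are analytic [Si74]. By [Sk72],
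$$1/\nu_x(u)\le c_x(u)\le \dim X/\nu_x(u).$$

We say that $u$ has *analytic singularities* if there are a rational $\lambda>0$ and a coherent ideal such that locally $u=\lambda\log\sum|f_j|^2+O(1)$, with generators $f_j$ of the ideal, and $u$ is smooth off its polar set. We use Demailly's regularisation in the following form ([De92], [DP04, 3.2], [DK01, 4.2]).

**Theorem.** *Let $\gamma+dd^cu\ge0$ on a compact manifold. There are functions $u_m\ge u$ with analytic singularities and numbers $\varepsilon_m\searrow0$ such that $\gamma+dd^cu_m\ge-\varepsilon_m\omega$ and, at every point $x$,*
$$c_x(u)^{-1}-\varepsilon_m\le c_x(u_m)^{-1}\le c_x(u)^{-1}.$$

In particular, the $u_m$ are smooth if $u$ is bounded.

**(0.4)** Let $B'\subset\mathbf C^d$ and $B''\subset\mathbf C^r$ be balls, and let $\Phi$ be psh near the closure of $B'\times B''$. For $y\in B'$ let $\xi_y$ be a linear functional on $\mathcal O(B'')$. Assume that $\xi_y(f)$ is holomorphic in $y$. Assume also that, locally uniformly in $y$, it is bounded by a constant times the supremum of $|f|$ on a compact set. Put
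$$\|\xi_y\|=\sup\Big\{|\xi_y(f)| : \int_{B''}|f|^2e^{-\Phi(y,\cdot)}\le1\Big\}.$$

**Theorem** (Berndtsson). *The function $\log\|\xi_y\|$ is psh on $B'$, or identically $-\infty$.*

For smooth $\Phi$ this is the dual form of [Be09, Theorem 1.1]. In general, approximate $\Phi$ from above by smooth psh functions. By Montel's theorem the corresponding norms decrease to $\|\xi_y\|$.

## 1. The degeneracy locus of a nef form

**(1.1)** Let $\alpha$ be a big form. Consider all $\psi$ with analytic singularities such that $\alpha+dd^c\psi\ge\delta\omega$ for some $\delta>0$. They exist by (0.3). Let $\Sigma(\alpha)$ be the intersection of their polar sets.

This class of functions is stable under $(\psi_1,\psi_2)\mapsto\log(e^{\psi_1}+e^{\psi_2})$. Hence $\Sigma(\alpha)$ is the polar set of a single such $\psi$.

**1.2 Proposition.** *Let $\alpha$ be nef and big, and let $V$ be an irreducible component of $\Sigma(\alpha)$. Then $\dim V>0$ and $\alpha|_V$ is not big.*

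**Proof.** Fix $\psi$ and $\delta$ as in (1.1), with polar set $\Sigma=\Sigma(\alpha)$. Suppose that $V$ is a point or that $\alpha|_V$ is big.

(I) We construct a composition of blow-ups $\pi:Y\to X$, an effective $\mathbf Q$-divisor $D$ on $Y$ and a smooth function $v$ on $Y$ with the following properties.

- (a) $\pi$ is an isomorphism over the general point of $V$. The strict transform $V'$ is smooth and is not contained in $\operatorname{Supp}D$.
- (b) $\pi^{-1}(\Sigma)\subset V'\cup\operatorname{Supp}D$.
- (c) $\alpha'=\pi^*\alpha-\Theta(D)+dd^cv$ is positive definite near $V'$.

First principalise the ideal of the other components of $\Sigma$ and make $V'$ smooth. By (0.3) there is a function $u$ with analytic singularities on $V'$ such that $\pi^*\alpha+dd^cu$ dominates a Hermitian form on $V'$. If $V$ is a point, take $u=0$.

Principalise the ideal of $u$ by blow-ups with smooth centres in $V'$, carrying them out in the ambient manifold. Then blow up, again in the ambient manifold, each component of the resulting divisor on $V'$. Now
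$$u=\log|s_{D_0}|^2+v\quad\text{on }V',$$
where $v$ is bounded and $D_0$ is an effective $\mathbf Q$-divisor on $Y$ not containing $V'$.

By (0.2) we can add a small exceptional divisor to $D_0$ so that the current in (c), restricted to $V'$, dominates a Hermitian form. Adding a still smaller effective divisor gives (b). By (0.3) we may then replace $v$ by a smooth function.

Extend $v$ smoothly to $Y$ and add a large multiple of $\sum\chi_k|f_{kl}|^2$. Here $(\chi_k)$ is a partition of unity and the $f_{kl}$ are local generators of the ideal of $V'$. This gives positivity in the normal directions too, hence (c).

(II) Let $U$ be a neighbourhood of $V'$ with $\alpha'>0$ on $\overline U$. Normalise $|s_D|\le1$ and put $w=\log|s_D|^2+v$. Then $\pi^*\alpha+dd^cw\ge\alpha'$.

By (b) and the Nullstellensatz, there is $N\ge1$ such that
$$\psi\circ\pi\ge N\log|s_D|^2-O(1)\quad\text{near }\partial U.$$
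Since $\alpha$ is nef, there is a smooth $h$ with $\alpha+dd^ch\ge-\frac{\delta}{2N}\omega$. Put $\psi_1=\frac1N\psi+(1-\frac1N)h$. Then $\alpha+dd^c\psi_1\ge\frac\delta{2N}\omega$, and $\psi_1\circ\pi\ge w-C$ near $\partial U$ for some constant $C$.

Define $\psi_2=\max(\psi_1\circ\pi,\,w-C)$ on $U$ and $\psi_2=\psi_1\circ\pi$ outside $U$. This function descends to $X$ and satisfies $\alpha+dd^c\psi_2\ge\delta'\omega$ for some $\delta'>0$. It is bounded near the general point of $V$. Regularising by (0.3) gives $V\not\subset\Sigma(\alpha)$, a contradiction. ∎

## 2. Subadjunction

**(2.1)** Let $\varphi$ have analytic singularities. Let $V\subsetneq X$ be irreducible of dimension $d>0$ and codimension $r$. Choose a log resolution $\pi:Y\to X$ of $\varphi$ and of the ideal of $V$, with simple normal crossing divisor $\sum E_i$. Write
$$\varphi\circ\pi=\sum a_i\log|s_{E_i}|^2+O(1),\qquad K_Y=\pi^*K_X+\sum(\ell_i-1)E_i .$$

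We call $V$ an *isolated centre* of $\varphi$ if the divisors with $\pi(E_i)\supset V$ satisfy the following: $a_i\le\ell_i$ for all of them, equality holds for at least one, and equality implies $\pi(E_i)=V$. Those with equality are called *critical*.

Equivalently, near the general point of $V$ the function $e^{-s\varphi}$ is integrable for all $s<1$, and $V$ is the non-integrability locus of $e^{-\varphi}$.

Let $V^\circ$ be the regular part of the normalisation of $V$.

**2.2 Theorem.** *Let $V$ be an isolated centre of $\varphi$. Let $\gamma$ be a form with $\gamma+dd^c\varphi\ge\delta\omega$ for some $\delta>0$. Then $-K_{V^\circ}$ has a singular metric, with quasi-psh local weights, whose curvature is at least $-(\kappa+\gamma)|_{V^\circ}$.*

**Proof.** We construct a measure $\mu$ on a dense open part of $V$ and show that it defines such a metric.

*(I) The measure.* A *stratum* is a component of an intersection of some of the $E_i$. Let $X'$ be the complement in $X$ of those images of strata which do not contain $V$. Let $m\ge1$ be the largest number of critical divisors through a point of $\pi^{-1}(X')$. The corresponding stratum maps onto $V$.

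Let $dV$ be the smooth volume form given locally by $e^k|dx|^2$, where $k$ is the weight of our metric on $K_X$. Thus $\kappa=dd^ck$. For $t\ge2$ put
$$\mu_t=t^{-m}e^{-(1-1/t)\varphi}\,dV .$$
Computing on $Y$, each critical divisor contributes a factor of order $t$ to the integral. So the $\mu_t$ have locally bounded mass on $X'$, and they tend to zero on $X'\setminus V$. From now on $t\to\infty$ along a fixed sequence for which $\mu_t$ converges weakly on $X'$. The limit $\mu$ is a measure on $V\cap X'$.

*(II) Local coordinates.* Fix any point $v\in V^\circ$, with image $x\in V$. We do not assume that $x\in X'$, nor that $V$ is smooth at $x$.

Choose coordinates $(y,z)$ centred at $x$ and a small product of balls $B=B'\times B''$ such that $V$ misses $\overline{B'}\times\partial B''$. The projection $p:V\cap B\to B'$ is then finite. If $B$ is small enough, there is a quadratic function $h$ with
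$$\gamma-\tfrac\delta2\,\omega\le dd^ch\le\gamma\quad\text{near }\overline B .$$
Then $\Phi_t=(1-1/t)(\varphi+h)$ is psh, and bounded above independently of $t$.

Let $Z\subset B'$ be the union of $p((V\cap B)\setminus X')$, the branch locus of $p$, and the critical values of $y\circ\pi$ on all strata contained in $\pi^{-1}(V)$. Over $B$ these strata are proper over $B'$. So $Z$ is a proper analytic subset.

Let $O$ be a small ball around a point of $B'\setminus Z$. Over $O$, the set $V$ is a disjoint union of graphs $z=z_j(y)$. At each point of $Y$ above such a graph there are coordinates $(y,\zeta_1,\dots,\zeta_r)$ in which the divisors $E_i$ through that point are coordinate hyperplanes $\zeta_i=0$. On a slice $y=\mathrm{const}$, the measure $e^{-\Phi_t}|dz|^2$ is comparable to
$$\prod_i|\zeta_i|^{2(\ell_i-a_i+a_i/t)-2}\,|d\zeta|^2 .$$
Moreover $z-z_j(y)$ vanishes on the critical divisors.

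Fix a small $\rho_0>0$ and put
$$I_{t,j}(y)=t^{-m}\int_{|z-z_j(y)|<\rho_0}e^{-\Phi_t(y,z)}|dz|^2 .$$
After shrinking $O$, the local description gives a constant $C$, independent of $t$ and of $y\in O$, with
$$C^{-1}\le I_{t,j}(y)\le C,\qquad\int_{|z-z_j(y)|<\rho_0}|z-z_j(y)|\,e^{-\Phi_t}|dz|^2\le C. \tag{1}$$

*(III) Norms of functionals.* Let $\|\cdot\|_t$ be the norm of (0.4) for the weight $\Phi_t$. Let $e_j$ be evaluation at $z_j(y)$. We claim that, uniformly on $O$,
$$t^m\|e_j\|_t^2\le(1+o(1))/I_{t,j}. \tag{2}$$
We also claim that for almost every $y\in O$, all constants $b_i$ and each $j$,
$$t^m\Big\|\sum_ib_ie_i\Big\|_t^2\ge(1-o(1))\,|b_j|^2/I_{t,j}. \tag{3}$$

To prove (2), let $\int|f|^2e^{-\Phi_t(y,\cdot)}\le1$. Since $\Phi_t$ is bounded above, Cauchy's estimates give $|f(z)-f(z_j)|\le C|z-z_j|$ for $|z-z_j|<\rho_0$. Apply the triangle inequality in $L^2(e^{-\Phi_t})$ on the ball $|z-z_j|<\rho$, where $\rho<\rho_0$. By (1) we get, for large $t$,
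$$|f(z_j)|\,\big(t^mI_{t,j}-C/\rho\big)^{1/2}\le1+C\rho^{1/2}.$$
Letting first $t\to\infty$ and then $\rho\to0$ gives (2).

To prove (3), choose a holomorphic function $G$ near $\overline B$ which vanishes on $X\setminus X'$ but on no component of $V\cap B$. Replacing $G$ by a power, we may assume that $|G|^2e^{-\varphi}$ is locally integrable off $V$. For almost every $y$, the same holds on the slice over $y$, and $G(y,z_j(y))\ne0$.

Multiply $G(y,\cdot)$ by a polynomial to obtain $f$ with $f(z_j)=1$ and $f(z_i)=0$ for $i\ne j$. By (1),
$$\int_{B''}|f|^2e^{-\Phi_t}=t^mI_{t,j}+O(1).$$
This proves (3).

*(IV) Positivity away from $Z$.* By (0.4), the functions $F_{t,j}=\log(t^m\|e_j\|_t^2)$ are psh on $O$. By (1)–(3) they are uniformly bounded above, and $F_{t,j}+\log I_{t,j}\to0$ almost everywhere. Hence a subsequence converges almost everywhere to a psh function $F_j$, and $I_{t,j}\to e^{-F_j}$ boundedly.

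By (1), the mass in each slice concentrates at $z_j(y)$. Therefore on the $j$-th graph
$$\mu=e^{k+h-F_j}|dy|^2. \tag{4}$$

Let $W$ be the connected component containing $v$ of the preimage of $B$ in the normalisation of $V$. If $B$ is small, $W$ is smooth and carries a nowhere vanishing holomorphic $d$-form $\eta$. The induced map $q:W\to B'$ is finite.

On $W\setminus q^{-1}(Z)$ write $\eta=b\,q^*dy$ and $\mu=e^{-w}|\eta|^2$. By (4),
$$w+k+h=F_j+\log|b|^2 \tag{5}$$
on the $j$-th graph. So $w+k+h$ is psh on $W\setminus q^{-1}(Z)$.

*(V) Extension across $Z$.* Consider the trace functional
$$\xi_y(f)=\sum_{v'\in q^{-1}(y)}b(v')\,f(z(v')),\qquad y\in B'\setminus Z .$$
By Cauchy–Schwarz, for $Q\Subset B'$,
$$\int_Q|\xi_y(f)|^2|dy|^2\le\deg q\int_{q^{-1}(Q)}|f\eta|^2 .$$
Thus $\xi_y(f)$ extends holomorphically to $B'$, and $\xi$ satisfies the hypotheses of (0.4). So $\log(t^m\|\xi_y\|_t^2)$ is psh on all of $B'$.

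By (1) and (2) these functions are bounded above on compact subsets of $B'\setminus Z$, uniformly for large $t$. Choose a disc centred at $0\in B'$ whose boundary misses $Z$. The maximum principle on its small translates gives a uniform upper bound on a neighbourhood of $0$.

By (3) and (5), the same constant bounds $w+k+h$ near $v$. Hence $w+k+h$ extends to a psh function near $v$, and there
$$dd^cw\ge-\kappa-dd^ch\ge-\kappa-\gamma .$$
All the local functions $w$ come from the one measure $\mu$. They are therefore the weights of a metric on $-K_{V^\circ}$. ∎

## 3. Existence of Mori subvarieties

**3.1 Theorem.** *Let $\theta$ be any form such that $\alpha=\kappa+\theta$ is nef and big. Let $V$ be an irreducible component of $\Sigma(\alpha)$. Then $K_{\tilde V}+\theta$ is not pseudo-effective.*

**Proof.** Take $\psi$ and $\delta$ as in (1.1), with polar set $\Sigma(\alpha)$. Let $c$ be the exponent $c_x(\psi)$ at a general point of $V$. Since $V$ is a component of the polar set, it is an isolated centre of $c\psi$. It has positive dimension by (1.2).

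Apply (2.2) with $\gamma=c\alpha-\frac{c\delta}2\omega$. We obtain weights $w$ on $-K_{V^\circ}$ with $dd^cw\ge-\kappa-\gamma$.

Suppose $K_{\tilde V}+\theta$ is pseudo-effective. We may take $\tilde V$ to be an isomorphism over $V^\circ$. Then $K_{V^\circ}$ has quasi-psh weights $w'$ with $dd^cw'\ge-\theta$. The sum $u=w+w'$ is a function on $V^\circ$, and
$$(1+c)\,\alpha+dd^cu\ge\tfrac{c\delta}2\,\omega .$$
Psh functions extend across the singular locus of a normal space. So $u$ extends to the normalisation of $V$, and the inequality holds on $\tilde V$. Thus $\alpha|_V$ is big, contradicting (1.2). ∎

**3.2 Corollary.** *Assume that $K_X$ is pseudo-effective. Let $\theta$ be a Hermitian form such that $\alpha=\kappa+\theta$ is nef. Then $\alpha$ is big, and every component of $\Sigma(\alpha)$ is a Mori subvariety.*

**Proof.** Bigness is clear. Let $V$ be a component. If $K_X|_V$ were pseudo-effective, $\alpha|_V$ would be big, against (1.2). If $K_{\tilde V}$ were pseudo-effective, so would be $K_{\tilde V}+\theta$, against (3.1). ∎

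We now prove parts (1)–(3) of the Main Theorem. If $K_X$ is not pseudo-effective, then $X$ itself is a Mori subvariety and all three are trivial. So we assume that $K_X$ is pseudo-effective.

**(3.3) Proof of (1).** A nef bundle is pseudo-effective on every subvariety, which gives one direction.

If $K_X$ is not nef, let $\tau>0$ be the smallest number for which $\alpha=\kappa+\tau\omega$ is nef. If $\Sigma(\alpha)$ were empty, $\alpha-\delta\omega$ would be nef for some $\delta>0$. So $\Sigma(\alpha)\ne\emptyset$, and (3.2) applies. ∎

**(3.4) Proof of (2).** The bundle $-K_X$ is ample on $C$. By [DP04, 3.3(i)], we can therefore choose $\kappa$ negative definite on a neighbourhood $U$ of $C$.

Let $\chi\ge0$ be smooth, zero on $C$, and equal to $1$ outside a compact subset of $U$. For large $M$, the form $\alpha=M\chi\omega$ is semipositive and $\theta=\alpha-\kappa$ is Hermitian. So (3.2) applies to $\alpha$.

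We have $C\subset\Sigma(\alpha)$. Otherwise a function $\psi$ as in (1.1) would be strictly subharmonic on the regular part of $C$ and subharmonic on its normalisation, which is impossible. Hence $C$ lies in a component of $\Sigma(\alpha)$. ∎

**(3.5) Proof of (3).** Let $P$ be the weakly compact convex set of positive $dd^c$-closed currents $S$ of bidimension $(1,1)$ with $\langle S,\omega\rangle=1$. By the Hahn–Banach theorem, as in [HL83], a form $\eta$ is strictly positive on $P$ if and only if $\eta+dd^cu>0$ for some smooth $u$.

Let $P'$ be the part of $P$ lying in the closed cone described in (3), and suppose $P'\ne P$. Separate a point of $P$ from $P'$ by a form, and add a suitable multiple of $\omega$. We obtain a form $\alpha$ which is non-negative on $P$ and whose zero set $F\subset P$ is non-empty and disjoint from $P'$. In particular $\alpha$ is nef.

On $F$ we have $\kappa<0$. By compactness, $N\alpha-\kappa>0$ on $P$ for large $N$. Replacing $\alpha$ by $N\alpha+dd^cu$, we may assume that $\alpha-\kappa$ is Hermitian. By (3.2), $\Sigma(\alpha)$ is a finite union of Mori subvarieties.

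Let $S\in F$ and let $Q\subset X\setminus\Sigma(\alpha)$ be compact. Take $\psi$ and $\delta$ as in (1.1), with polar set $\Sigma(\alpha)$, and a smooth $h$ with $\alpha+dd^ch\ge-\varepsilon\omega$. The regularised maximum $u$ of $\psi$ and $h-C$ is smooth and satisfies $\alpha+dd^cu\ge-\varepsilon\omega$. For large $C$ it equals $\psi$ near $Q$. Hence
$$0=\langle S,\alpha+dd^cu\rangle\ge\delta\int_QS\wedge\omega-\varepsilon .$$
Since $\varepsilon$ is arbitrary, $S$ is supported on $\Sigma(\alpha)$. Thus $S\in P'$, a contradiction. ∎

## 4. Rational curves on threefolds

**(4.1)** In this section $\dim X=3$ and $T=\kappa+dd^cu\ge0$. A curve is called *negative* if it is irreducible and $K_X$ has negative degree on it. We assume that negative curves exist.

For an irreducible subvariety $V$, let $\nu(V)$ be the generic Lelong number of $u$ along $V$. For a curve $C$, put $c(C)=\sup_{x\in C}c_x(u)$.

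A negative curve has $\nu(C)>0$. Otherwise the functions $u_m$ of (0.3) restrict to $C$ and give $K_X\cdot C\ge0$. Since Lelong numbers are bounded on $X$, the number
$$c=\inf\{c(C): C\text{ negative}\}$$
is finite and positive. If a surface $S$ contains a negative curve $C$, then $c\,\nu(S)\le c(C)\,\nu(S)\le1$.

**4.2 Lemma.** *The infimum $c$ is attained.*

**Proof.** Otherwise there are distinct negative curves $C_j$ with $c(C_j)$ strictly decreasing to $c$. By (0.3) the numbers $\nu(C_j)$ have a positive lower bound. Passing to a subsequence, all $C_j$ lie in one irreducible surface $S$ with $a=\nu(S)>0$, and none lies in its singular locus.

The current $T-a[S]$ has generic Lelong number zero along $S$. By Siu's theorem, its generic Lelong numbers $\nu_j$ along $C_j$ tend to zero. Hölder's inequality gives $1/c(C_j)\le a+\nu_j$. Hence $c\ge1/a\ge c(C_j)$, a contradiction. ∎

**(4.3) Proof of (4a).** We distinguish two cases.

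*(I) Every irreducible surface $S$ containing a negative curve has $c\,\nu(S)<1$.*

Choose a negative curve $C$ with $c(C)=c$, and let $\tilde C$ be its normalisation. Only finitely many surfaces have $\nu(S)$ above a given positive level. So there is $b<1/c$ with $\nu(S)\le b$ for all $S\supset C$.

Let $u_m$ be as in (0.3), and let $c_m$ be its exponent at a general point of $C$. Then $c_m\to c$, so $c_mb<1$ for large $m$. Hence $C$ is an isolated centre of $c_mu_m$.

Apply (2.2) with $\gamma=c_m(\kappa+2\varepsilon_m\omega)$, take degrees, and let $m\to\infty$. We get
$$\deg K_{\tilde C}\le(1+c)\,K_X\cdot C<0 .$$
So $C$ is rational and $K_X\cdot C=-1$.

*(II) Some irreducible surface $S$ containing a negative curve has $c\,\nu(S)=1$.*

Write $cT=[S]+R$. Let $g:\tilde S\to S$ be the minimal resolution of the normalisation, and put $L=(1+c)\,g^*K_X$. We claim that for every irreducible curve $\Gamma\subset\tilde S$,
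$$L\cdot\Gamma\ge K_{\tilde S}\cdot\Gamma\qquad\text{if }\Gamma^2\ge0, \tag{6}$$
$$L\cdot\Gamma\ge(K_{\tilde S}+\Gamma)\cdot\Gamma\qquad\text{if }\Gamma^2\le0\text{ and }L\cdot\Gamma<0. \tag{7}$$

Let $R_m\ge-\varepsilon_m\omega$ be regularisations of $R$ as in (0.3). Their polar sets do not contain $S$. Take a log resolution $\pi:Y\to X$ of $S$ and $R_m$. Let $S'$ be the strict transform of $S$ and $\sigma:S'\to\tilde S$ the induced map. In cohomology,
$$(1+c)\,\pi^*K_X=\pi^*(K_X+S+R_m)=K_Y+S'+B+\beta .$$
Here $\beta\ge-\varepsilon_m\pi^*\omega$ is the non-divisorial part of $\pi^*R_m$, which has bounded potentials. The divisor $B$ does not contain $S'$, and $S'+B$ has simple normal crossing support. By adjunction,
$$L-K_{\tilde S}=D+\sigma_*(\beta|_{S'}),\qquad D=\sigma_*(B|_{S'}).$$

The divisor $D$ is effective. Indeed, it is the sum of the effective contribution of $R_m$ and of $g^*K_S-K_{\tilde S}$. The latter is effective by the conductor formula and the minimality of the resolution; see [Pe98, 4.10.2]. Since $\sigma^*\Gamma$ is effective, we also have
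$$\sigma_*(\beta|_{S'})\cdot\Gamma=\beta\cdot\sigma^*\Gamma\ge-\varepsilon_m\int_\Gamma g^*\omega .$$
If $\Gamma^2\ge0$, then $D\cdot\Gamma\ge0$. Letting $m\to\infty$ gives (6).

If $L\cdot\Gamma<0$, then $g(\Gamma)$ is a negative curve, so $c(g(\Gamma))\ge c$. The current $[S]+R_m$ is no more singular than $cT$. Therefore every component of $B$ whose image contains $g(\Gamma)$ has coefficient at most $1$.

The strict transform of $\Gamma$ in $S'$ lies on at most one component of $B$, and that component meets $S'$ transversally. So $\Gamma$ has coefficient at most $1$ in $D$. If moreover $\Gamma^2\le0$, then $D\cdot\Gamma\ge\Gamma^2$. Letting $m\to\infty$ gives (7).

It is enough to find a rational curve $\Gamma\subset\tilde S$ with $-3\le L\cdot\Gamma<0$. Since $c>0$, its image then has $K_X$-degree $-1$ or $-2$. By (7) and adjunction, any irreducible $\Gamma$ with $L\cdot\Gamma<0$ and $\Gamma^2\le0$ will do.

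By assumption $L$ is negative on some curve. If $\tilde S$ is not projective, all its curves have $\Gamma^2\le0$ and we are done.

Let $\tilde S$ be projective. Choose an extremal ray $\mathbf R_+z$ of $\overline{NE}(\tilde S)$ with $L\cdot z<0$. If $z\cdot\Gamma<0$ for some irreducible curve $\Gamma$, then $\Gamma^2<0$ and $\Gamma$ spans the ray, so again we are done.

Otherwise $z$ is nef. Applying (6) to very ample curves and passing to the limit gives $K_{\tilde S}\cdot z\le L\cdot z<0$. By the cone theorem [Mo82], the ray is spanned by a rational curve $\Gamma$ with $-3\le K_{\tilde S}\cdot\Gamma\le L\cdot\Gamma<0$. ∎

**(4.4) Proof of (4b).** Suppose $K_X$ is pseudo-effective but not nef. By (1) there is a Mori subvariety $V$, and $\dim V\le2$. If $V$ is a curve, we apply (4a).

If $V$ is a surface, then $\tilde V$ has Kodaira dimension $-\infty$. By the classification of surfaces [BHPV04], it is projective or of class VII. In the projective case the pull-back of $K_X$ is not pseudo-effective, so it is negative on some curve, and (4a) applies again. ∎

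This completes the proof of the Main Theorem.

**4.5 Problem.** Let $\dim X\ge4$, and suppose that $X$ has Mori subvarieties and that all of them lie in class $\mathcal C$. They are then uniruled. Must $X$ contain a rational curve on which $K_X$ is negative? The argument of Section 3 does not control this sign.
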